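\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Eis}{Eis}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\Act}{\mathrm{Act}}
\newcommand{\Gys}{\mathrm{Gys}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
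\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hm}{\widehat{\mathfrak m}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}

\title[Integral categorical local Langlands at generic parameters]{Integral categorical local Langlands for unitary and odd orthogonal groups at generic parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a quasi-split unitary group or a split odd special orthogonal group over a $p$-adic field, and let $\ell\neq p$ be an odd prime. We prove the categorical local Langlands conjecture of Fargues--Scholze for $G$, with integral and with mod $\ell$ coefficients, over the whole locus of generic $L$-parameters. This is the locus on which the conjecture matches compact sheaves with perfect complexes. The prime $\ell$ need not be banal, and centralizers of parameters may be non-abelian and disconnected. The arithmetic input is the classical correspondence in characteristic zero. We give applications to the torsion cohomology of local Shimura varieties.
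\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be a finite extension of $\mathbb Q_p$, let $\ell\neq p$ be an odd prime, and put $k=\overline{\mathbb F}_\ell$ and $O=W(k)$. For a quasi-split group $G$ over $E$ with connected centre, let $X=X_G$ be its stack of $L$-parameters over $O$, and let $Z=Z_G$ be the ring of functions on $X$. Fargues and Scholze \cite{FS} define an action $\star$ of $\Perf(X)$ on the category $\D(\Bun_G,O)$. A Whittaker datum gives a Gelfand--Graev representation, which we view as a sheaf $\cW$ on the trivial stratum of $\Bun_G$. We obtain a functor
\[
\Act:\Ind\Perf(X)\longrightarrow \D(\Bun_G,O),\qquad \cE\longmapsto\cE\star\cW .
\]
The categorical conjecture \cite[Conjecture X.3.5]{FS} says that its right adjoint identifies compact sheaves with coherent complexes of quasi-compact support and nilpotent singular support.

For $G=\GL_n$, Nguyen \cite{Ngu23,Ngu} treated, with rational and with mod $\ell$ coefficients, the components of $X$ whose parameters are sums of irreducible representations that are pairwise distinct up to unramified twist. He also showed that there the category splits along the strata of $\Bun_G$. Zou \cite{Zou} extended both results to parameters of Langlands--Shahidi type and to integral coefficients. For classical groups and $\overline{\mathbb Q}_\ell$-coefficients, the work of Hansen--Mann \cite{HM} and Helm--Solleveld--Xu \cite{HSX} reduces many cases of the conjecture to a compatibility between Whittaker coefficients and Eisenstein series. Under this and further hypotheses, Castro \cite{Cas} describes the correspondence at generic parameters. We do not use that compatibility. Our goal is to prove the integral conjecture for unitary and odd orthogonal groups at all generic parameters.

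\subsection{Main results}

A semisimple parameter $\phi$ is \emph{generic} if $H^0(W_E,\hg(1))$ contains no non-zero nilpotent element. If $\widehat M$ is a minimal Levi subgroup through which $\phi$ factors, this means that $H^2(W_E,\hg/\hm)=0$. The parameter is of \emph{Langlands--Shahidi type} if all of $R\Gamma(W_E,\hg/\hm)$ vanishes. The generic parameters form an open subset $U\subset\Spec Z$. It is the largest open subset over which nilpotent singular support forces a coherent complex to be perfect. We denote localization to $U$ by a subscript $U$. We write $\D_\phi$ and $\D_\phi^b$ for the categories of compact sheaves on $\Bun_G$ and on its stratum $b$, completed at $\phi$ (see \S\ref{ss:complete}).

\begin{theorem}\label{thm:main}
Let $G$ be a quasi-split unitary group, a split odd special orthogonal group, or $\GL_n$, and let $\ell\neq p$ be odd.
\begin{enumerate}
\item The functor $\Act:\Ind\Perf(X_U)\to\D(\Bun_G,O)_U$ is an equivalence. The same holds after base change to any $O$-algebra, in particular to $\overline{\mathbb F}_\ell$.
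\item If $\phi$ is of Langlands--Shahidi type, there is an orthogonal decomposition
\[
\D_\phi=\bigoplus_{b\in B(G)}i_{b!}\,\D_\phi^b .
\]
\end{enumerate}
\end{theorem}

There is no condition on $p$, on the ramification of $G$ or on the depth, and $\ell$ may be small compared with the rank. The parameters of \cite{Ngu,Zou} are generic and their centralizers are tori. The centralizer of a generic parameter of a classical group is a product of general linear, symplectic and orthogonal groups of arbitrary size. We include $\GL_n$ in the statement because it occurs in Levi subgroups and needs no separate argument.

The theorem does not give the full conjecture for these groups: we do not treat non-generic parameters or $\ell=2$. For classical groups it uses the local Langlands correspondence of Arthur, Mok and others, and its comparison with the Fargues--Scholze parameters \cite{DHKZ}. It therefore inherits the dependence of those works on the twisted weighted fundamental lemma. The precise input is (R4) in \S\ref{sec:reps}.

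\subsection{Some ideas of the proof}

Suppose first that $\phi$ is irreducible modulo $\ell$. After inverting $\ell$, the theorem follows from \cite{HKW}, as in \cite{BHN}. For $\GL_n$ the integral statement rests on an explicit description of the block. We replace that description by a geometric argument. The first Chern class of the tautological line bundle on a minuscule Hecke stack gives an operator of degree two. It commutes with a second Hecke operator only up to a term supported where the two legs meet. This relation forces the Whittaker coefficients of projective representations to be free over the deformation ring of $\phi$. Then the right adjoint of $\Act$ is also a left adjoint, and an integrality argument turns the rational equivalence into an integral one. Lefschetz operators were brought into the mod $\ell$ correspondence by Dat \cite{Dat12}. Our use of them is suggested by the link between derived Satake and singular support in \cite{AG}. Ambidexterity is also a step in the proof of the geometric Langlands conjecture by Gaitsgory, Raskin and their collaborators.

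For a general generic $\phi$, we follow \cite{Ngu23,Zou} in cutting the standard Hecke operator into pieces indexed by the constituents of $\phi$. The main step is that each piece preserves the sheaves whose stalks are projective representations in degree zero (Proposition \ref{prop:hecke}). The unwanted cohomology of a stalk is killed by an explicit polynomial in a Weil group operator. It also carries Demazure operators, and these reduce the polynomial to $1$. Full faithfulness can then be checked in codimension one, as in Soergel's treatment of deformed category $\OO$. Essential surjectivity follows by induction on the strata.

\subsection{Some applications}

In \S\ref{sec:app} we compute all Hecke operators on mod $\ell$ representations with irreducible parameter, for every odd $\ell$. For unramified unitary similitude groups in an odd number of variables, minuscule coweights and banal $\ell$, such a formula is proved in \cite{Ngu}. We also show that the generic part of the cohomology of the standard basic local Shimura varieties is projective and lies in the middle degree.

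\section*{Notation}
\begin{itemize}
\item A \emph{classical group} is a quasi-split unitary group for a quadratic extension $F/E$, or a split odd special orthogonal group. Outside the unitary case we put $F=E$. In a Levi subgroup, $\GL_a$ means $\mathrm{Res}_{F/E}\GL_a$. Our constructions are compatible with products and Weil restriction \cite[\S IX.6]{FS}, and we apply them to Levi subgroups without comment.
\item $\std$ is the standard representation of $\widehat G$. We put $V=\std$ in the orthogonal case and $V=\std\oplus\std^\vee$ otherwise. It is a representation of ${}^LG$. A representation and its vector bundle on $X$ have the same name. For $\GL_n$, the Hecke operator $T_\std$ is normalized to raise degrees.
\item For a representation $\tau$ of $W_F$, we write $\tau^*$ for its conjugate dual in the unitary case and for its dual otherwise.
\item $\kappa$ is either $k$ or an algebraically closed field containing $O[1/\ell]$. We put $\Lambda=O$ in the first case and $\Lambda=\kappa$ in the second.
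\item $S_\phi$ is the centralizer of $\phi$. A parameter is \emph{irreducible} if it factors through no proper parabolic subgroup.
\item The functors $i_{b!}$, $i_b^*$ and the left adjoint $i_{b\sharp}$ of $i_b^*$ are renormalized as in \cite{Zou}. Parabolic induction is normalized.
\end{itemize}

\section{Generalities on $\Bun_G$}

\subsection{Completion at a parameter}\label{ss:complete}

The complex of maps between two compact sheaves is bounded, with cohomology finitely generated over $Z$ \cite{FS,DHKM2}. For a semisimple parameter $\phi$ over $\kappa$, let $(Z_\phi,\mathfrak m)$ be the completion of $Z\otimes_O\Lambda$ at $\phi$, and put $X_\phi=X\times_{\Spec Z}\Spec Z_\phi$. Let $\D_\phi$ be the category of compact objects of $\D(\Bun_G,O)\otimes_ZZ_\phi$. Equivalently, it is the thick subcategory of $\D(\Bun_G,\Lambda)$ generated by the local cohomology objects $R\Gamma_{\mathfrak m}\cF$ with $\cF$ compact. It is a Krull--Schmidt category with an action of $\Perf(X_\phi)$.

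Define $\D_\phi^b$ in the same way. Its objects are bounded complexes of finitely generated projective representations of $G_b(E)$ over $Z_\phi$, and they have minimal models. Its indecomposable projectives are the projective covers of the irreducible $\kappa$-representations whose parameter, viewed in ${}^LG$, is $\phi$. An object $\cF$ of $\D_\phi$ has finitely many non-zero stalks and is an iterated extension of the $i_{b!}i_b^*\cF$.

\subsection{Eisenstein series}

Let $P$ be a standard parabolic subgroup with Levi factor $M$. We write $\Eis_P$ for the normalized functor $\Eis_{P!}$ of \cite{HHS}, defined with the six functors of \cite{Sch}. It is transitive and preserves compact objects. Let $\sigma$ be a representation on a semistable stratum of $\Bun_M$ with image $b\in B(G)$. By \cite[\S2.2]{HHS},
\begin{equation}\label{eq:dominant}
\Eis_P\sigma\simeq i_{b!}\Ind\sigma\quad\text{or}\quad \Eis_P\sigma\simeq i_{b\sharp}\Ind\sigma
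\end{equation}
according as the slopes of the $M$-bundle are dominant or antidominant for $P$. Here $\Ind$ is parabolic induction to $G_b(E)$.

The next lemma adapts an argument of Braverman--Gaitsgory \cite{BG}. For the Borel subgroup it is \cite[Theorem 6.1]{Ham}.

\begin{lemma}\label{lem:filtration}
For a representation $Y$ of $({}^LG)^I$, the functor $T_Y\Eis_P$ has a finite $W_E^I$-equivariant filtration with associated graded $\Eis_PT_{Y|{}^LM}$. It is indexed by the change in the degree of the $P$-bundle, the least dominant piece being a subobject. It is functorial in $Y$ and compatible with fusion and tensor products. The same holds for representations of $\widehat G^I$, with legs over $F$.
\end{lemma}

\begin{proof}
By base change, $T_Y\Eis_P\cF$ is a pushforward from the stack of modifications $\cE\dashrightarrow\cE'$ together with a $P$-reduction of $\cE$. Over $\Bun_P\times(\Div^1)^I$ this stack is a form of the Beilinson--Drinfeld Grassmannian. Stratify it by the semi-infinite orbits of $P$ \cite[\S VI.3]{FS}. The disjoint union of the strata is the stack $\Hck_P$ of modifications of $P$-bundles. The degree of the reduction of $\cE'$ goes up under specialization, so excision gives a filtration in the stated order.

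The map $\Hck_P\to\Hck_M\times_{\Bun_M}\Bun_P$ that remembers the second $P$-bundle is a form of $\mathrm{Gr}_P\to\mathrm{Gr}_M$. It takes the Satake sheaf $\cS_Y$ to its constant term, which is $\cS_{Y|{}^LM}$ up to a shift and a Tate twist on each component \cite[\S\S VI.7, IX.7]{FS}. The shift is the change in $\dim\Bun_P$, and the twist is the change in the local system defined by $\delta_P^{1/2}$. Both are absorbed by the normalization of $\Eis_P$. The construction is functorial in $\cS_Y$ and commutes with base change in the legs. For a tensor product, stratify both steps of the convolution stack.
\end{proof}

In particular, excursion operators act on $\Eis_P\cF$ through $Z_G\to Z_M$. Thus $\Eis_P$ commutes with $R\Gamma_{\mathfrak m}$ and induces a functor $\D_{\phi_M}\to\D_\phi$ whenever $\phi_M$ is a parameter of $M$ above $\phi$.

\begin{corollary}\label{cor:filtration}
Let $\cE$ be a direct summand, on $X_\phi$, of the bundle of a tilting representation. For $\sigma\in\D_{\phi_M}$, the object $\cE\star\Eis_P\sigma$ has a filtration, natural in $\sigma$, with associated graded $\Eis_P(\cE|_{X_M}\star\sigma)$. Every map of such bundles lifts to a filtered map whose associated graded is given by its restriction to $X_M$.
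\end{corollary}

\begin{proof}
By \cite[\S VIII.5]{FS}, a map between tilting bundles on $X$ is an equivariant regular function of finitely many values of the universal parameter. So it is a sum of composites of maps of representations and Weil group operators, and Lemma \ref{lem:filtration} applies to each of these. Lift in this way the idempotent defining $\cE$. Filtered endomorphisms with zero associated graded are nilpotent, so a polynomial in the lift is an idempotent lift.
\end{proof}

\section{Stacks of $L$-parameters}

The stack $X$ is reduced, and it is a flat local complete intersection of relative dimension $0$ over $O$ \cite{DHKM1}. The ring $Z_M$ is finite over $Z_G$ \cite{DHKM2}. Representations of $\widehat G$ generate $\Perf(X)$ on each component, and tilting bundles have no higher cohomology \cite[\S VIII.5]{FS}.

\subsection{Generic parameters}

The points of $X$ at which $H^0(W_E,\hg(1))$ contains a non-zero nilpotent element form a closed subset. Its image in $\Spec Z$ is closed, with complement $U$. By \cite[Theorem VIII.2.9]{FS}, Theorem \ref{thm:main}(1) is therefore the categorical conjecture over $U$.

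Let $\phi$ be semisimple over $\kappa$. It comes from an irreducible parameter
\[
\phi_M=(\tau_1,\dots,\tau_r,\phi')\quad\text{of}\quad M=\GL_{a_1}\times\dots\times\GL_{a_r}\times G',
\]
where $G'$ is classical, and is absent for $G=\GL_n$. The $\tau_i$ are unique up to permutation and, in the classical case, up to replacing $\tau_i$ by $\tau_i^*$. We call the resulting tuples the \emph{conjugates} of $\phi_M$. We have $\std\circ\phi'=\psi_1\oplus\dots\oplus\psi_u$, with distinct irreducible $\psi_j\simeq\psi_j^*$ of the same parity as $\std\circ\phi$. The centralizer of $\phi_M$ is $\mathbb G_m^r\times A$, where $A=\{\pm1\}^u$. We denote its coordinate characters by $e_i$ and $\epsilon_j$.

If $H^0(W_E,\hg(1))$ contains a non-zero nilpotent element, then $\phi$ factors through a parabolic subgroup whose nilradical contains this element. Conversely, weight vectors for $\mathbb G_m^r$ of non-zero weight are nilpotent. By Tate duality, $\phi$ is thus generic if and only if $H^2(W_E,\hg/\hm)=0$. In that case
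\begin{equation}\label{eq:generic}
\tau_i(\pm1)\not\simeq\tau_j\quad(j\neq i),
\end{equation}
and for classical $G$ the same holds with $\tau_j$ replaced by $\tau_j^*$ or by any constituent of $\phi'$.

Let $\tau$ be one of the $\tau_i$. We say that $\tau$ has type A if $G=\GL_n$ or $\tau\not\simeq\tau^*$. Otherwise it has type B if it is one of the $\psi_j$, type C if its parity is opposite to that of $\std\circ\phi$, and type D in the remaining case. Let $m$ be the number of $\tau_i$ that are conjugate to $\tau$. The corresponding factor of $S_\phi$ is $\GL_m$, $\mathrm O_{2m+1}$, $\mathrm{Sp}_{2m}$ or $\mathrm O_{2m}$, respectively. The stabilizer of $\phi_M$ in the relative Weyl group is
\[
\Sigma=\Sigma^0\rtimes\Omega,
\]
where $\Sigma^0$ is the Weyl group of $S_\phi^0$, and $\Omega$ is generated by one sign change for each $\tau$ of type D. We call $\phi$ \emph{regular} if $|\Sigma|=1$ and \emph{subregular} if $|\Sigma|=2$.

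Let $R_\tau$ and $R'$ be the universal deformation rings of $\tau$ and $\phi'$. The ring $R_\tau$ is finite free over $\Lambda[[t]]$, and is a power series ring in one variable if $\tau\not\simeq\tau(1)$. The ring $R'$ is finite free over $\Lambda$ (see Lemma \ref{lem:torus}). We have
\[
X_{\phi_M}=\bigl[\Spec\bigl(R_{\tau_1}\widehat\otimes\cdots\widehat\otimes R_{\tau_r}\otimes R'\bigr)/(\mathbb G_m^r\times A)\bigr].
\]
Every vector bundle on this stack is a sum of line bundles $\OO(\chi)$ attached to characters $\chi$ of $\mathbb G_m^r\times A$. Put $R=Z_{\phi_M}$. This ring and the modules $\Gamma(\OO(\chi))$ are finite free over $\Lambda[[t_1,\dots,t_r]]$. The reduced scheme underlying $\Spec(R\otimes_\Lambda\kappa)$ is irreducible and parametrizes unramified twists.

\subsection{Some vector bundles}

Let $\cC$ be the completion of $\Lambda[W_F]$ along the kernel of $\std\circ\phi$. The elements of this kernel act on the bundle $\std$ over $X_\phi$ with characteristic polynomial congruent to a power of the variable modulo $\mathfrak m$. As $\End(\std)$ is finite over $Z_\phi$, the action extends to $\cC$. For each constituent $\tau$ of $\std\circ\phi$, choose a corresponding primitive idempotent $e_\tau\in\cC$, and put
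\[
V_\tau=e_\tau\std .
\]
Then $\std\simeq\bigoplus_\tau V_\tau^{\oplus\dim\tau}$, and $V_\tau^\vee\simeq V_{\tau^*}$ if $G$ is classical. On $X_{\phi_M}$ we have
\begin{equation}\label{eq:weights}
V_\tau\simeq\bigoplus_{\tau_i\simeq\tau}\OO(e_i)\oplus\bigoplus_{\tau_i^*\simeq\tau}\OO(-e_i)\oplus\bigoplus_{\psi_j\simeq\tau}\OO(\epsilon_j),
\end{equation}
where only the first sum occurs for $\GL_n$. Since $R_\tau$ is topologically generated by matrix coefficients, the map $e_\tau\cC e_\tau\to R_\tau$ is surjective.

\begin{lemma}\label{lem:geometry}
Let $\phi$ be generic.
\begin{enumerate}
\item The map $X_{\phi_M}\to X_\phi$ is schematically dominant.
\item Let $U'\subset\Spec Z_\phi$ be the open set of points that are regular, or subregular of characteristic $0$. The preimages of its complement in $\Spec R$ and in $X_\phi$ have codimension at least $2$.
\item If $\phi$ is regular, then $X_{\phi_M}\simeq X_\phi$.
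\item Let $\tau$ have type B or C, and let $s$ be the involution of $R_\tau$ induced by $*$. Then $R_\tau$ is free over $R_\tau^s$ with a basis $1,t$ such that $s(t)=-t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over an algebraically closed field, the orbits of irreducible parameters of Levi subgroups under unramified twisting have closed images in $\Spec Z$. These images form a locally finite partition. Over the generic part of such an orbit, $X_P\to X_M$ is smooth of relative dimension $0$ for each parabolic $P$ with Levi factor $M$. This follows from the vanishing of $H^2$ and the Euler characteristic formula. So the parameters whose semisimplification lies in a subset of codimension $c$ of this generic part form a subset of dimension at most $-c$. In each orbit, the conditions $|\Sigma|>1$ and $|\Sigma|>2$ have codimension at least $1$ and $2$. This proves (2).

It also shows that every irreducible component of $X_\kappa$ through $\phi$ contains a point whose semisimplification is a regular generic twist of $\phi_M$. There $R\Gamma(W_E,\hg/\hm)=0$, so the point is semisimple and $X_M\to X$ is \'etale at it. Since $X$ is flat and reduced, (1) follows.

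For (3), lift to $\cC$ the central idempotents attached to the $\tau_i$ and the $\tau_i^*$. On $X_{\phi_M}$ these lifts are the projections onto the corresponding summands of $\std$. By (1) they decompose the universal parameter on $X_\phi$, compatibly with its bilinear form. This defines the inverse map.

For (4), the $(-1)$-eigenspace of $s$ on the tangent space $H^1(W_F,\mathrm{ad}\,\tau)$ contains the unramified twists. In type B the whole tangent space has dimension $1$, by \eqref{eq:generic}. In type C the eigenspace is $H^1(W_E,\mathfrak r)$, where $\mathfrak r\subset\hg/\hm$ is the symmetric square or Asai representation of weight $2e_i$. Here $h^0(\mathfrak r)=1$ and $h^2(\mathfrak r)=0$, so $h^1(\mathfrak r)=1$. Hence the anti-invariants of $R_\tau$ are generated over $R_\tau^s$ by one element $t$. It is not a zero divisor, because $s$ fixes no irreducible component pointwise.
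\end{proof}

\subsection{Irreducible parameters modulo $\ell$}

Let $G$ be classical and let $\phi=\phi'$ be irreducible over $k$. Let $I^\ell$ be the maximal subgroup of the inertia group $I_E$ of pro-order prime to $\ell$. Let $T$ be the identity component of the centralizer of $\phi(I^\ell)$, with Lie algebra $\ft$.

\begin{lemma}\label{lem:torus}
The group $T$ is a torus, and $R'/\ell\simeq k[\Delta]$ for a finite abelian $\ell$-group $\Delta$ on which $A$ acts by automorphisms. For a non-zero weight $a$ of $T$ on $V$, let $W_a\subset W_E$ be its stabilizer.
\begin{enumerate}
\item $W_a$ acts on $V_a\otimes k[\Delta]$ by $\rho_a\otimes\theta_a$, where $\rho_a$ is a $k$-representation of dimension prime to $\ell$ and $\theta_a:W_a\to\Delta$ is a homomorphism.
\item The map $\prod_a\theta_a$ induces a split surjection from the maximal abelian pro-$\ell$ quotient of $\prod_aW_a$ onto $\Delta$.
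\item For each $\chi\in\Ext^1_\Z(\Delta,k)\subset H^2(\Delta,k)$ there is $h\in H^2(W_E,\ft)$ such that $\theta_a^*\chi=a_*(h|_{W_a})$ for all $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $T$ is not a torus. The group $I_E$ acts on it through a finite cyclic $\ell$-group, which preserves a Borel subgroup by Steinberg's theorem. In characteristic $\ell$, its fixed points on the unipotent radical have positive dimension. So the reduced connected centralizer of $\phi(I_E)$ is not a torus. Frobenius preserves a Borel subgroup of this centralizer, and thus $\phi(W_E)$ normalizes a non-trivial unipotent subgroup. By the Borel--Tits theorem this contradicts irreducibility.

A deformation of $\phi$ to an Artinian $k$-algebra with maximal ideal $\mathfrak n$ can be made constant on $I^\ell$. The deformations are then classified by $H^1(W_E,\Hom(X^*(T),1+\mathfrak n))$. The coinvariants of $X^*(T)$ form a finite $2$-group, as $T^{W_E}\subset A$. By universal coefficients, the deformation functor is $\Hom(\Delta,1+\mathfrak n)$ with
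\[
\Delta=H_1(W_E,X^*(T)\otimes\Z_\ell).
\]
This group is finite, because $H_0$ and $H_2$ vanish rationally and the Euler characteristic is zero. The universal parameter is the product of $\phi$ and a cocycle with values in $T$. On $V_a$ this cocycle gives the map $\theta_a:H_1(W_a,\Z_\ell)\to\Delta$ induced by $a$. Assertion (3) is the naturality of the universal coefficient map $\Ext^1(H_1,k)\to H^2$.

The centralizer of $\phi(I^\ell)$ is a product of general linear, orthogonal and symplectic groups of multiplicity spaces. Its factors must be $\GL_1$, $\mathrm O_1$ or $\mathrm O_2$. Hence the non-zero weights of $V$ are the elements of a basis of $X^*(T)$ and their negatives. Each $V_a$ is a sum of one or two irreducible representations of $I^\ell\cap W_F$ of the same dimension. This gives (1). Finally, $a\mapsto([a]-[-a])/2$ splits the surjection from the permutation module on the non-zero weights onto $X^*(T)\otimes\Z_\ell$. Shapiro's lemma gives (2).
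\end{proof}

\section{Representations of classical groups}\label{sec:reps}

We use the following known results.

\begin{enumerate}
\item[(R1)] Second adjointness holds over $O$, and parabolic induction preserves finitely generated projective representations \cite{DHKM2}. The induction of the generic unramified twist of an irreducible $\kappa$-representation is absolutely irreducible \cite[Theorem 5.1]{Dat05}.

\item[(R2)] The representation $\cW$ is projective and finitely generated in each depth. For a suitable Whittaker datum of $M$, there is a natural isomorphism $\Hom(\cW,\Ind\sigma)\simeq\Hom(\cW_M,\sigma)$ \cite{DHKM3}.

\item[(R3)] Let $\pi$ be an irreducible $\kappa$-representation of a pure inner form of a classical group. Then $\pi^\vee\simeq\pi^\vartheta$, where $\vartheta$ is trivial in the orthogonal case and is conjugation by an antilinear isometry in the unitary case. This theorem of M\oe glin--Vign\'eras--Waldspurger is proved for modular coefficients in \cite[\S3.4]{Tri}.

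\item[(R4)] Let $\kappa$ have characteristic $0$. The pure inner forms of classical groups have a local Langlands correspondence satisfying the endoscopic character identities \cite{Art,Mok,KMSW,Ish}. A packet is indexed by the characters of the component group, and discrete series have discrete parameters. A tempered packet has exactly one member that is generic for a given Whittaker datum \cite{Ato}. The Fargues--Scholze parameter is the semisimplification of the classical one \cite[Theorem II]{DHKZ}. For inner forms of $\GL_n$ this comparison is \cite[Theorem 6.6.1]{HKW}.
\end{enumerate}

For a classical group the basic strata of $\Bun_G$ correspond to the pure inner forms. A classical parameter with generic semisimplification $\phi$ has no monodromy. So, in characteristic $0$, the basic strata carry exactly $|\pi_0(S_\phi)|$ irreducible representations with parameter $\phi$. Moreover, a supercuspidal representation of any Levi subgroup of any $G_b$ has irreducible parameter as soon as this parameter is generic.

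By (R4), a connected component of $\Spec Z$ involves finitely many Bernstein components of each $G_b(E)$ in characteristic $0$. Projective representations are $O$-flat, so the depth is also bounded integrally. In particular the corresponding summand of $\cW$ is compact. We write $\cW$ also for its image in $\D_\phi$.

\section{The supercuspidal case}

\begin{theorem}\label{thm:cusp}
Let $\phi$ be irreducible over $\kappa$. Then $\Act:\Perf(X_\phi)\to\D_\phi$ is an equivalence. The objects $\OO(\chi)\star\cW$, for $\chi$ a character of $S_\phi$, are the indecomposable projective representations in $\D_\phi$, placed in degree $0$.
\end{theorem}

For $\GL_n$ this is contained in the $t$-exact equivalence of \cite{Zou}; see also \cite{Ngu}. In this section $G$ is classical, so $X_\phi=[\Spec R'/A]$. The category $\D_\phi$ is supported on the basic strata. Thus $\D_\phi=\Perf(\mathcal H)$, where $\mathcal H$ is a direct factor of a product of Hecke algebras of pro-$p$ level. It is finite free over $\Lambda$.

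\subsection{Characteristic zero, and exactness}

Suppose that $\kappa$ has characteristic $0$. Then $X_\phi=BA$, the category $\D_\phi$ is a sum of $|A|$ copies of $\Perf(\kappa)$ indexed by the packet, and $\cW$ is the generic member. The autoequivalences $\OO(\chi)\star(-)$ permute the members up to shift. By \cite[Theorem 1.0.2]{HKW}, the multiplicity of $\pi'$ in the Euler characteristic of $T_Y\pi$ is the multiplicity in $Y|_A$ of the character comparing $\pi$ and $\pi'$. It is non-zero for some irreducible $Y$. So the characters of $A$ act transitively on the packet, hence simply transitively. Therefore $\Act$ is an equivalence.

\begin{lemma}\label{lem:exact}
For any $\kappa$, the functors $\OO(\chi)\star(-)$ preserve projective representations in degree $0$.
\end{lemma}

\begin{proof}
The involution $\vartheta$ acts on $\Bun_G$, by conjugating hermitian bundles in the unitary case. On each basic stratum it induces the involution of (R3). Let $\mathbb D$ be the composite of $\vartheta^*$ and Bernstein--Zelevinsky duality. The latter sends the projective cover of $\pi$ to that of $\pi^\vee$. So $\mathbb D$ preserves $\D_\phi$ and fixes each indecomposable projective.

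We have $\mathbb DT_\std\simeq T_{\std^\vee}\mathbb D$, and this isomorphism inverts the Weil group action \cite[Theorem IX.2.2 and Proposition IX.5.3]{FS}. Hence $\mathbb D$ exchanges the actions of $V_{\psi_j}$ and $V_{\psi_j}^\vee$. Both bundles are $\OO(\epsilon_j)$, so $\mathbb D$ commutes with every $\OO(\chi)\star(-)$.

Let $P$ be projective, and let $Q^\bullet$ be the minimal model of $\OO(\chi)\star P$. By self-duality $Q^{-i}\simeq Q^i$. If its top degree $c$ were positive, an isomorphism $Q^{-c}\to Q^c$ would define a map $Q^\bullet\to Q^\bullet[2c]$. By minimality this map is not null-homotopic. But $\Hom(P,P[2c])=0$.
\end{proof}

This proves Theorem \ref{thm:cusp} in characteristic $0$. From now on $\kappa=k$.

\subsection{The Lefschetz operator}

In this subsection sheaves have coefficients in $k$. A $G$-bundle has an underlying orthogonal bundle $\cE$ on the Fargues--Fontaine curve of $E$; in the unitary case we take the trace of the hermitian form. The weights of $V$ are the signed coordinate vectors, each with multiplicity one. Write $(\alpha,\beta)$ for their standard inner product. Up to shift and twist, $\cS_V$ is the constant sheaf on a smooth stack of minuscule modifications $\cE\dashrightarrow\cE'$. On this stack $(\cE+\cE')/\cE$ is a line bundle on the leg. Its first Chern class defines a natural transformation
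\[
L:T_V\longrightarrow T_V(1)[2].
\]

Let $(x,y)$ be the coordinates on $(\Div^1)^2$ and let $i$ be the diagonal. The fibre of $\OO(y)$ at $x$ is a line bundle trivialized off the diagonal. Its Chern class with support is a map $i_*k\to k(1)[2]$. For fixed $y$ it restricts to $c_1(\OO(1))$, which is non-zero \cite{Far}. So it trivializes the invertible sheaf $i^!k(1)[2]$. For a sheaf $\mathcal G$ over $(\Div^1)^2$ and $f\in\End(i^*\mathcal G)$, let $\Gys(f)$ be the composite
\[
\mathcal G\to i_*i^*\mathcal G\xrightarrow{f}i_*i^*\mathcal G=\mathcal G\otimes i_*k\to\mathcal G(1)[2].
\]

\begin{lemma}\label{lem:commutator}
Identify $T_V^xT_V^y\cF$ with $T_V^yT_V^x\cF$ by fusion, and let $L$ act at the leg $x$. Then
\[
L_{T_V^y\cF}-T_V^y(L_\cF)=\Gys(C),
\]
where $C\in\End_{\widehat G}(V\otimes V)$ is independent of $\cF$. Up to a global sign, the diagonal entry of $C$ on the line $V_\alpha\otimes V_\beta$ is $(\alpha,\beta)$.
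\end{lemma}

\begin{proof}
Let $\cS$ be the fusion product of two copies of $\cS_V$ on the local Hecke stack. It is the pushforward from the convolution stack for either order of the two steps. The line bundles of the step at $x$ give two maps $L',L'':\cS\to\cS(1)[2]$, which induce the two terms on the left. Off the diagonal, the two convolution stacks and their line bundles are identified. So $L'-L''$ is naturally a class with support in the diagonal. Since $\cS$ is universally locally acyclic, $i^!\cS(1)[2]=i^*\cS$. The class is thus $\Gys(C)$ for an endomorphism $C$ of $i^*\cS=\cS_{V\otimes V}$.

To compute $C$, extend the legs to $F$ and apply the constant term functor of a Borel subgroup. It sends $\cS$ to the local system $V\boxtimes V$. In each convolution stack the attracting locus is stratified by pairs $(\alpha,\beta)$, and each stratum is an iterated affine bundle over its torus-fixed section. This gives a filtration of $V\boxtimes V$ preserved by $L'$. On the piece $(\alpha,\beta)$, the map $L'$ is the Chern class of the restriction of the line bundle to the fixed section. The same holds for $L''$, with a second filtration. Off the diagonal both filtrations are split by the lines $V_\alpha\boxtimes V_\beta$, and this splitting of a local system extends over the diagonal.

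Hence the diagonal entry of $L'-L''$, as a class with support, is that of the ratio of the two line bundles on the fixed section. There $\cE$ is a sum of weight line bundles $\cE_\alpha$. The step at $x$ has line bundle $\cE_\alpha(x)|_x$. Performing the step at $y$ first replaces $\cE_\alpha$ by $\cE_\alpha((\alpha,\beta)y)$. So the ratio is the $(\alpha,\beta)$-th power of $\OO(y)|_x$, with its given trivialization.
\end{proof}

Let $\cR$ be the algebra on $X_\phi$ defined by the $A$-cover $\Spec R'\to X_\phi$.

\begin{proposition}\label{prop:free}
For every projective representation $P$ in $\D_\phi$, the $R'$-module $\Hom(\cW,\cR\star P)$ is free.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:exact} this module is $O$-free. So we may reduce $\cW$, $\cR$ and $P$ modulo $\ell$. Put $Q=\cR\star P$. We must show that $N=\Hom(\cW,Q)$ is free over $k[\Delta]$.

Fix a geometric point $x$ of $\Div^1$ and trivialize the Tate twist there. An element $t\in\ft$ is an endomorphism of $V$ over $\Spec k[\Delta]$. For any $\cR$-module $Q'$ in $\D(\Bun_G,k)$, define
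\[
\xi_{Q'}:Q'\xrightarrow{\ t\ }T^x_{V^\vee}T^x_VQ'\xrightarrow{\ L\ }T^x_{V^\vee}T^x_VQ'[2]\xrightarrow{\ \mathrm{ev}\ }Q'[2].
\]
By Lemma \ref{lem:exact}, $Q$ is projective, so $\xi_Q=0$. The functor $\RHom(\cW,-)$ on $\cR$-modules is corepresented by $\cR\star\cW$. By Yoneda's lemma, the natural transformation $\RHom(\cW,\xi)$ is given by an element of $\Hom(\cW,\cR\star\cW[2])=0$. It is therefore null, also on objects with a group action.

Apply this to the $W_E^I$-equivariant object $Q'=T_{V^{\boxtimes I}}Q$. We have $\RHom(\cW,Q')=V^{\boxtimes I}\otimes N$, where $W_E^I$ acts through the universal parameter. Equivariant objects embed fully faithfully in sheaves on $\Bun_G\times(\Div^1)^I$ \cite[Proposition IX.1.1]{FS}. Lemma \ref{lem:commutator}, applied to each leg in turn, gives
\[
\xi_{Q'}=\sum_{j\in I}\Gys_j\bigl(\mathrm{tr}_1((t\otimes1)C)\bigr).
\]
The partial trace commutes with a maximal torus containing $T$, so it is diagonal. Its entry on $V_\beta$ is $\pm\sum_\alpha\alpha(t)(\alpha,\beta)=\pm2\beta(t)$. It therefore equals $\pm2t$.

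The action of $\ft$ on the universal representation is $W_E$-equivariant. So $\Gys(t)$ is the cup product with the cycle class of $t$ at $x$, an element of $H^2(x\times\Div^1,\ft)=H^2(W_E,\ft)$. Every class arises in this way: the cycle class map is Poincar\'e dual to the injection of $H^0(\ft^\vee(1))$ into the stalk at $x$. We conclude:
\begin{equation}\label{eq:kills}
\textstyle\sum_{j\in I}\mathrm{pr}_j^*h\ \text{ acts by zero on }V^{\boxtimes I}\otimes N\quad\text{for all }h\in H^2(W_E,\ft),
\end{equation}
as a map of degree two in the derived category of $k[W_E^I]$-modules.

Put $\Pi_1=\prod_aW_a$. Choose a minimal set of $c$ generators of $\Delta$ and lift them to $\Pi_1$. This gives a map from $\Pi=\Pi_1\times\Z^c$ to $\Pi_1^{c+1}\subset W_E^I$, for a suitable $I$, and a surjection $\Pi\to\Delta$. Restrict \eqref{eq:kills} to $\Pi$ and to the summand given by the spaces $V_a$. By Lemma \ref{lem:torus}(1) this summand is $\rho\otimes N$, where $\Pi$ acts on $N$ through $\Delta$ and $\dim\rho$ is prime to $\ell$. Take the trace over $\rho$ and use Lemma \ref{lem:torus}(3). Since classes in $\Ext^1_\Z(\Delta,k)$ are additive under pullback, we find that
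\[
\chi\cup\mathrm{id}_N\in H^2(\Delta,\End_kN)\quad\text{inflates to zero on $\Pi$, for all }\chi\in\Ext^1_\Z(\Delta,k).
\]

We claim that this inflation map is injective. Let $K\subset K'$ be the kernels of $\Z^c\to\Delta$ and $\Pi\to\Delta$. Then $K'$ is the extension of $\Pi_1$ by $K$ pulled back from $\Z^c$. Suppose that a homomorphism $K'\to\mathbb F_\ell$ is non-zero on $K$. As $K\subset\ell\Z^c$, pushing out $\Z^c$ gives a non-split abelian extension of $\Delta$ by $\mathbb F_\ell$ that splits over $\Pi_1$. Maps from $\Pi_1$ to finite $\ell$-groups are continuous, so this contradicts Lemma \ref{lem:torus}(2). Now suppose that an extension of $\Delta$ by $\End_kN$ splits over $\Pi$. The splitting maps $K'$ to an $\mathbb F_\ell$-vector space, so it kills $K$. Its restriction to $\Z^c$ is then a splitting over $\Delta$. This proves the claim.

Thus all these classes $\chi$ kill $\Ext^*_\Delta(N,k)$. That module is finitely generated over the ring they generate, so it is bounded. Hence $N$ has finite projective dimension over $k[\Delta]$, and is free.
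\end{proof}

\subsection{Proof of Theorem \ref{thm:cusp}}

By Lemma \ref{lem:exact}, $\Act$ restricts to a functor $\mathsf a$ from finitely generated projective $R'\rtimes A$-modules to finitely generated projective $\mathcal H$-modules. By Proposition \ref{prop:free}, it has a right adjoint $\mathsf c$ between these categories. Both become equivalences after inverting $\ell$, by the case of characteristic $0$.

Both algebras are symmetric over $O$. For $\mathcal H$ use evaluation at $1$, for which the double cosets and their inverses give dual bases up to units. For $R'\rtimes A$ use an $A$-invariant lift of the standard trace of $k[\Delta]$. So on both sides $\Hom(P,P')$ is naturally $O$-dual to $\Hom(P',P)$. It follows that $\mathsf c$ is also left adjoint to $\mathsf a$. The two adjunctions give
\[
z:\mathrm{id}\to\mathsf{ac}\to\mathrm{id},\qquad z'\colon\mathrm{id}\to\mathsf{ca}\to\mathrm{id}.
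\]
After inverting $\ell$, all four maps are isomorphisms, and the triangle identities give
\[
\mathsf c(z_P)=(z'_{\mathsf cP})^{-1},\qquad\mathsf a(z'_\cE)=(z_{\mathsf a\cE})^{-1}.
\]
All endomorphism rings here are finite free over $O$. Hence $z_P^{-1}$ is integral over $O$, and so lies in $O[z_P]$. The same holds for $z'_\cE$. Thus the unit $\mathrm{id}\to\mathsf{ca}$ is a split injection and the counit $\mathsf{ac}\to\mathrm{id}$ is a split surjection. They are rational isomorphisms between lattices, so they are isomorphisms. \qed

\section{Spectral actions}

From now on $\phi$ is generic.

\subsection{Combinatorial description of the strata}

A \emph{datum} is a tuple
\[
\x=((\tau_1,d_1),\dots,(\tau_r,d_r);\epsilon),
\]
where $(\tau_1,\dots,\tau_r,\phi')$ is a conjugate of $\phi_M$, the $d_i$ are integers, and $\epsilon$ is a character of $A$. We view $(d_1,\dots,d_r;\epsilon)$ as a character $\chi$ of $\mathbb G_m^r\times A$, and put
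\[
\sigma_\x=\OO(\chi)\star\cW_M,\qquad\cF_\x=\Eis_P\sigma_\x\in\D_\phi .
\]
By Theorem \ref{thm:cusp}, $\sigma_\x$ is an indecomposable projective representation on a semistable stratum of $\Bun_M$, and $\End(\sigma_\x)=R$. By Corollary \ref{cor:filtration}, $\cE\star\cF_\x$ is filtered by the $\cF_{\x+\omega}$, where $\omega$ runs over the weights of $\cE$ on $X_{\phi_M}$.

The \emph{slope vector} of $\x$ has entries $d_i/a_i$, each repeated $a_i$ times, followed by zeros. Let $|\x|$ be its Euclidean norm, and define $|b|$ similarly for $b\in B(G)$. A proper generization of $b$ has smaller norm. The datum is \emph{dominant} if the $d_i/a_i$ are weakly decreasing, and non-negative when $G$ is classical. In that case \eqref{eq:dominant} gives $\cF_\x=i_{b_\x!}I_\x$, where $I_\x=\Ind\sigma_\x$ is projective.

Let $B$ be the object $\cF_\x$ with $\chi$ trivial. By (R2), $\Hom(\cW,B)$ is free of rank one over $R$. By \eqref{eq:generic} and Lemma \ref{lem:geometry}(4), we can choose coordinates $t_i$ on which $\Sigma^0$ acts by signed permutations, with $R=R^{\Sigma^0}\otimes_{\Lambda[t]^{\Sigma^0}}\Lambda[t]$. As $\ell$ is odd, $\End_{R^{\Sigma^0}}(R)$ is free over $R$ and is generated by $R$ and the Demazure operators of the simple reflections \cite{Dem}.

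\begin{proposition}\label{prop:End}
Up to isomorphism, $B$ does not depend on the chosen conjugate of $\phi_M$. Its action on $\Hom(\cW,B)$ identifies $\End(B)$ with
\[
\mathcal N=\End_{R^{\Sigma^0}}(R)\rtimes\Omega .
\]
\end{proposition}

\begin{proof}
Put $\sigma=\cW_M$. By the geometric lemma, $\Hom(\Ind_{P'}\sigma,\Ind_P\sigma)$ is free of rank $|\Sigma|$ over $R$, for all $P,P'$ with Levi factor $M$. Let $\fp\subset R$ be a prime of height at most one. Let $\pi_\fp$ be the simple quotient of $\sigma$ over an algebraic closure of its residue field. Then $\Hom(B,\Ind\pi_\fp)$ has dimension $|\Sigma|$. Call $\fp$ \emph{exceptional} if it is fixed by a reflection outside $\Sigma^0$.

\emph{The representation $\Ind\pi_\fp$ is irreducible if $\fp$ is not exceptional, and has exactly two isomorphism classes of constituents if it is.} If $\ell\in\fp$, this is (R1). Otherwise $\fp$ gives a regular or subregular generic parameter $\phi_\fp$ in characteristic $0$. Its irreducible representations on the basic strata have cuspidal supports indexed by the characters of the group $A_\fp$ attached to $\phi_\fp$. By Corollary \ref{cor:filtration}, the line bundles $\det V_\psi$ permute the corresponding blocks transitively. By (R4), each block thus contains $|\pi_0(S_{\phi_\fp})|/|A_\fp|$ of these representations. This number is $2$ if $\fp$ is exceptional and $1$ otherwise. The generic constituent has multiplicity one by (R2), and the assertion follows. For $\GL_n$ it is immediate from the classical correspondence.

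Taking $\fp$ of height zero, we see that $\End(B)$ embeds in $\End_{R^\Sigma}(R)$, with equality generically. The ring $R$ is Cohen--Macaulay, and $\End(B)$ and $\mathcal N$ are free over it. So they may be compared at primes of height one.

Suppose first that $M$ is maximal. If $\Sigma=1$, the composite of generators $\Ind_P\sigma\to\Ind_{\overline P}\sigma\to\Ind_P\sigma$ is an element of $R$. At each $\fp$, both representations become the projective cover of the irreducible representation $\Ind\pi_\fp$. So this element is a unit, and the two inductions are $R$-linearly isomorphic.

If $\Sigma=\{1,s\}$, the two conjugates of $\phi_M$ coincide. At a non-exceptional prime, $\End(B)$ is free of rank $4$ over $R^s$ and has an absolutely simple module of dimension $2$. So it is an Azumaya algebra and equals $\End_{R^s}(R)$, as does $\mathcal N$. At an exceptional prime, $R_\fp$ is a discrete valuation ring with a uniformizer $t$ such that $s(t)=-t$. There
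\[
\End(B)_\fp=R_\fp\oplus R_\fp t^{c}\partial,\qquad\partial=(1-s)/2t,
\]
for some $c\geq0$. This ring has two simple modules only for $c=1$, when it is $R_\fp\rtimes\Sigma$.

In general, apply these results to the Levi subgroups in which $M$ is maximal, and induce in stages. This proves the first assertion. It also gives $\mathcal N\subset\End(B)$. Indeed, each simple reflection of $\Sigma$ comes from such a Levi subgroup after crossing walls whose reflections do not fix $\phi_M$. The $R$-linear isomorphisms across those walls change the generator of $\Hom(\cW,B)$ only by a unit.

At a non-exceptional prime, $\mathcal N$ is all of $\End_{R^\Sigma}(R)$. At an exceptional prime, it is the hereditary order $R\rtimes\Sigma$, which has two simple modules and whose proper overorders are maximal. As $\End(B)$ also has two simple modules there, the two rings agree.
\end{proof}

\begin{proposition}\label{prop:blocks}
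The indecomposable projectives of $\D_\phi^b$ are the indecomposable summands of the $I_\x$ with $\x$ dominant and $b_\x=b$. The object $B$ has $|\Omega|$ isomorphism classes of indecomposable summands, and $\cW$ is one of them.
\end{proposition}

\begin{proof}
The ring $\mathcal N$ is Morita equivalent to $R^{\Sigma^0}\rtimes\Omega$. It has $|\Omega|$ simple modules, each of dimension $|\Sigma^0|$. Let $\pi_1,\dots,\pi_{|\Omega|}$ be the corresponding simple quotients of $B$, and let $\bar\sigma$ be the simple quotient of $\cW_M$. Each $\pi_j$ is a quotient of the induction of a simple subquotient of $\cW_M$. By the geometric lemma this subquotient must be $\bar\sigma$. So there is a surjection
\[
\Ind\bar\sigma\longrightarrow\textstyle\bigoplus_j\pi_j .
\]
On both sides $\Hom(B,-)$ has dimension $|\Sigma|$, so it vanishes on the kernel. But every non-zero subrepresentation of $\Ind_P\bar\sigma$ has $\bar\sigma$ as a quotient of its Jacquet module. It therefore receives a non-zero map from $\Ind_{\overline P}\cW_M\simeq B$. Hence the kernel is zero, and every constituent of $\Ind\bar\sigma$ is a quotient of $B$.

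Let $\x$ be dominant. The group $G_{b_\x}$ is a product of groups attached to basic strata of smaller groups. On each factor, $I_\x$ has the form $\cL\star B$, where $\cL$ is a tensor product of powers of the line bundles $\det V_\tau$. So Proposition \ref{prop:End} applies to $I_\x$, and so does the preceding argument. Thus every constituent of $\Ind\bar\sigma_\x$ is a quotient of $I_\x$, where $\bar\sigma_\x$ is the simple quotient of $\sigma_\x$.

Now let $\pi$ be an irreducible representation of $G_b(E)$ with parameter $\phi$, and let $P_\pi$ be its projective cover. It is $\Lambda$-flat, so it has an irreducible quotient over a point of $\Spec Z_\phi$ of characteristic $0$. By Lemma \ref{lem:geometry}(1), this point is generic and has minimal Levi subgroup $M$. By (R4), the cuspidal support of the quotient has irreducible parameter, so it is a quotient of some $\sigma_\x$ with $b_\x=b$. Hence $\Hom(P_\pi,I_\x)\neq0$. By Nakayama's lemma and exactness of induction, $\pi$ is a constituent of some $\Ind\bar\sigma_\y$ with $b_\y=b$. This proves the first assertion.

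By (R2), $\Hom(\cW,\pi)$ vanishes for all these $\pi$ except one of the $\pi_j$, for which it has dimension one. So $\cW$ is the projective cover of that $\pi_j$.
\end{proof}

\subsection{Functional equations}

\begin{lemma}\label{lem:moves}
The isomorphism class of $\cF_\x$ is unchanged by the following operations.
\begin{enumerate}
\item Exchange adjacent entries $(\tau,d)$ and $(\tau',d')$, where $\tau\not\simeq\tau'$ or $|d-d'|\leq1$.
\item For classical $G$, replace the last entry $(\tau,d)$ by $(\tau^*,-d)$, where $\tau$ has type A or D.
\end{enumerate}
\end{lemma}

\begin{proof}
By transitivity we may assume that $G$ is a general linear group and $r=2$ in (1), and that $r=1$ in (2).

If $\tau\not\simeq\tau'$ in (1), or if $\tau$ has type A in (2), then $\phi$ is regular. Both objects are then $\cL\star B$ for the same line bundle $\cL$, by Proposition \ref{prop:End}. For $\x=((\tau,d),(\tau,d+1))$ we have $\cF_\x=i_{b\sharp}\sigma_\x$. By Proposition \ref{prop:blocks}, $\D_\phi^{b'}=0$ for every proper generization $b'$ of $b$. So $\cF_\x=i_{b!}\sigma_\x$, which proves (1).

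Let $\tau$ have type D. Fix $\epsilon$ and write $\cF_d$ for $\cF_\x$. The object $V_\tau\star\cF_d$ is an extension of $\cF_{d+1}$ by $\cF_{d-1}$. We first split it. The bundle $V_\tau$ is self-dual of rank two, so there is an isomorphism
\[
J:V_\tau\otimes(\det V_\tau)^{-1}\longrightarrow V_\tau .
\]
The line bundle $\det V_\tau$ is trivial on $X_{\phi_M}$, so $(\det V_\tau)^{-1}\star\cF_d\simeq\cF_d$. Hence $J$ induces an $R$-linear filtered endomorphism $j$ of $V_\tau\star\cF_d$. It acts on the two pieces by elements $j_+,j_-\in R$. At the closed point, $J$ is an $\mathrm O_2$-equivariant isomorphism between the standard representation and its twist by the determinant. It is therefore diagonal, with opposite non-zero entries. So $j_+-j_-$ is a unit, and the idempotent $(j-j_-)/(j_+-j_-)$ gives an $R$-linear isomorphism
\begin{equation}\label{eq:split}
V_\tau\star\cF_d\simeq\cF_{d-1}\oplus\cF_{d+1}.
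\end{equation}

By Proposition \ref{prop:End}, the sign change $s$ acts on $\cF_0$ by an $s$-semilinear automorphism. It therefore acts on $\cF_{-1}\oplus\cF_1$. Its component $\cF_1\to\cF_1$ is an $s$-semilinear element of $\End(\cF_1)=R$, so it is zero. Hence $\cF_1$ is a summand of $\cF_{-1}$. The latter is indecomposable, since its endomorphism ring is $R$ by \eqref{eq:dominant}. So $\cF_1\simeq\cF_{-1}$. Now \eqref{eq:split} and Krull--Schmidt cancellation give $\cF_d\simeq\cF_{-d}$ by induction.
\end{proof}

\subsection{Sheaves with projective stalks}

Let $\cP$ be the class of objects of $\D_\phi$ whose stalks are all projective representations in degree $0$. Let $\cP^+$ be the class of objects whose stalks are bounded complexes of projectives in degrees $\geq0$. By Proposition \ref{prop:blocks}, $\cP$ is generated under extensions and summands by the $\cF_\x$ with $\x$ dominant. Adding the shift $[-1]$ generates $\cP^+$.

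\begin{proposition}\label{prop:hecke}
The bundles $V_\tau$ and $V_\tau^\vee$ preserve $\cP$ and $\cP^+$. Hence so does $T_V$.
\end{proposition}

\begin{proof}
It suffices to apply these bundles to $\cF_\x$ with $\x$ dominant. By \eqref{eq:weights}, the graded pieces have data $\x\pm e_i$ or $\x+\epsilon_j$. The latter are dominant. In $\x\pm e_i$, move the modified entry to the position prescribed by its slope. The entries with the same label $\tau_i$ that it passes have degree $d_i$, so Lemma \ref{lem:moves}(1) applies. The result is dominant, unless $G$ is classical and the modified entry is $(\tau_i,-1)$.

If $\tau_i$ has type A or D, move this entry to the end, replace it by $(\tau_i^*,1)$, and move it back. Lemma \ref{lem:moves} allows each step. It remains to treat $V_\tau$ for $\tau$ of type B or C.

\emph{Suppose first that all $d_i$ vanish.} Then $\cF_\x=\cL\star B$ for a line bundle $\cL$, so $\End(\cF_\x)=\mathcal N$. Let $t\in R_\tau$ be as in Lemma \ref{lem:geometry}(4), and let $t_1,\dots,t_m\in R$ be its copies for the entries labelled $\tau$. Lift $t$ to $\gamma\in e_\tau\cC e_\tau$. This is an endomorphism of $V_\tau$, so on $V_\tau\star\cF_\x$ it commutes with $\mathcal N$. For an irreducible representation $\pi$ on a stratum $b$ and an integer $c\neq0$, consider the $\mathcal N[\gamma]$-module
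\[
\Phi=\Hom\bigl(i_b^*(V_\tau\star\cF_\x),\pi[c]\bigr).
\]
The graded pieces lying in $\cP$ contribute nothing to $\Phi$. The others are the $m$ pieces $\cF_{\x-e_i}$, on which $\gamma$ acts by $-t_1,\dots,-t_m$. Hence
\[
f=(\gamma+t_1)\cdots(\gamma+t_m)
\]
kills $\Phi$. In types B and C the sign change $s_j$ of $t_j$ lies in $\Sigma^0$, so $\partial_j=(1-s_j)/2t_j$ lies in $\mathcal N$. The annihilator of $\Phi$ is a two-sided ideal, so it contains
\[
\partial_m f-(s_mfs_m)\partial_m=(\gamma+t_1)\cdots(\gamma+t_{m-1}).
\]
Repeating this for $m-1,\dots,1$, we find that it contains $1$. Thus $\Phi=0$. The minimal model of every stalk therefore lies in degree $0$, and $V_\tau\star\cF_\x\in\cP$.

\emph{In general}, let $\x''$ consist of $\epsilon$ and the entries of $\x$ of degree $0$. It is a datum for a smaller classical group. We have $\cF_\x=\Eis_Q(\sigma_+\boxtimes\cF_{\x''})$ for a parabolic subgroup $Q$, where $\sigma_+$ comes from the entries of positive degree. Apply Corollary \ref{cor:filtration} to $Q$. The pieces $\cF_{\x\pm e_i}$ with $d_i>0$ were treated above. The remaining piece is $\Eis_Q(\sigma_+\boxtimes(V_\tau\star\cF_{\x''}))$.

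We know that $V_\tau\star\cF_{\x''}$ lies in $\cP$. It is supported on standard modifications of semistable bundles, whose isotropic subbundles have degree at most $1$. So it is built from summands of objects $\cF_\y$ with $\y$ dominant of total degree at most $1$. Append such a $\y$ to the positive part of $\x$. An entry $(\tau',1)$ of $\y$ need only pass entries of smaller positive slope, and these have labels different from $\tau'$. Lemma \ref{lem:moves}(1) concludes the proof.
\end{proof}

\begin{lemma}\label{lem:bound}
For every datum $\x$, the object $\cF_\x$ lies in $\cP^+$. Its stalk at $b$ vanishes if $|b|>|\x|$, and is projective in degree $0$ if $|b|=|\x|$.
\end{lemma}

\begin{proof}
Suppose first that $M$ is maximal. If $\x$ is not dominant, then $\cF_\x=i_{b\sharp}\sigma_\x$, which gives the second assertion. We prove the first. For classical $G$, write $\x=((\tau,d);\epsilon)$. Then $\cF_{\x-e_1}$ is the subobject in the filtration of $V_{\tau^*}\star\cF_\x$, and the other pieces have degree at least $d$. The class $\cP^+$ is stable under fibres, so Proposition \ref{prop:hecke} and descending induction on $d$ apply. For a general linear group, Lemma \ref{lem:moves} reduces us to $\x=((\tau,d),(\tau,d'))$. Then $\cF_{\x+e_2}$ is the fibre of $V_\tau\star\cF_\x\to\cF_{\x+e_1}$, and we use induction on $d'-d$.

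In general, let $\x$ be non-dominant. It fails to be dominant for some standard Levi subgroup $M'$ in which $M$ is maximal. By the case just treated, Proposition \ref{prop:blocks} for $M'$ and transitivity, $\cF_\x$ is built by extensions from summands of sums of objects $\cF_\y[-c]$ with $c\geq0$. Here either $|\y|<|\x|$, or $c=0$ and the slope vector of $\y$ is the $M'$-dominant conjugate of that of $\x$. In the second case the pairing of the slope vector with the sum of the positive roots has increased. There are finitely many slope vectors of bounded norm, so the lemma follows by induction.
\end{proof}

\section{On the categorical local Langlands conjecture}

\subsection{Full faithfulness}

\begin{proposition}\label{prop:ff}
The functor $\Act:\Perf(X_\phi)\to\D_\phi$ is fully faithful.
\end{proposition}

\begin{proof}
For a vector bundle $\cE$, put $\cA(\cE)=\RHom(\cW,\cE\star\cW)$. Let $K(\cE)$ be the cone of $R\Gamma(X_\phi,\cE)\to\cA(\cE)$. It suffices to show that $K(Y)=0$ for every representation $Y$ of $\widehat G$ on a finite free $O$-module. These complexes are obtained by flat base change from complexes over $Z$. So a result for one parameter applies at the corresponding point of $\Spec Z_\phi$ for any other $\phi$.

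If $\cF\in\cP$, then $\RHom(\cW,\cF)$ lies in degree $0$. By Proposition \ref{prop:blocks} and (R2), it is a summand of a sum of modules $\Gamma(X_{\phi_M},\OO(\epsilon))$. It is thus a maximal Cohen--Macaulay $Z_\phi$-module. By Proposition \ref{prop:hecke}, this applies to $\cA(V^{\otimes c})$ for all $c$.

\smallskip
\emph{Step 1: $\phi$ is regular.} Here $X_\phi=X_{\phi_M}$ and $\cW=B$. Given $\chi$, we have $\OO(\chi)\star\cW=\cF_\x$, and we may choose the conjugate of $\phi_M$ so that $\x$ is dominant. If some $d_i$ is non-zero, then $\cF_\x$ is supported away from the trivial stratum, and both $R\Gamma(\OO(\chi))$ and $\cA(\OO(\chi))$ vanish. Otherwise $\cA(\OO(\chi))=\Hom(\cW_M,\sigma_\x)$. By Corollary \ref{cor:filtration} the comparison map is the one for $M$, which is an isomorphism by Theorem \ref{thm:cusp}.

\smallskip
\emph{Step 2: $\phi$ is subregular of characteristic $0$.} Every vector bundle is now a summand of a sum of tensor powers of $V$. So $\cA(\cE)$ is torsion-free, contains $\Gamma(\cE)$, and agrees with it over the regular locus. Since $H^2(W_E,\hg)=0$ and $H^1(W_E,\hg)\simeq\mathfrak s=\mathrm{Lie}\,S_\phi$, Luna's slice theorem identifies $X_\phi$ with the base change of $[\mathfrak s/S_\phi]$ to the completion of its ring of invariants.

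Suppose that $S_\phi^0$ is a torus. Let $\cE_\rho$ be the bundle of an irreducible representation $\rho$ of $S_\phi$. The sum $\bigoplus_\rho\cA(\cE_\rho)\otimes\rho^\vee$ is a ring between $\kappa[[\mathfrak s^\vee]]$ and its fraction field. Only the $\rho$ trivial on $S_\phi^0$ contribute, so this ring is finite over $\kappa[[\mathfrak s^\vee]]$. By normality the two are equal.

Otherwise $\mathfrak s$ is the sum of its centre and $\mathfrak{sl}_2$. Let $\Theta$ be the bundle attached to $\mathfrak{sl}_2$. Let $v:\OO\to\Theta$ be the tautological section, and $v^*:\Theta\to\OO$ its transpose for the Killing form. The function $f=v^*v\in Z_\phi=R^\Sigma$ defines the non-regular locus, and $f\notin\mathfrak m^2$. By Propositions \ref{prop:End} and \ref{prop:blocks}, $\End(\cW)=Z_\phi$, and $\cW$ has no non-zero map to another indecomposable projective. By Proposition \ref{prop:hecke}, the stalk of $\Theta\star\cW$ on the trivial stratum is projective. Write $v_j$ and $v_j^*$ for the components of $v$ and $v^*$ on its summands isomorphic to $\cW$. As $f=\sum_jv_j^*v_j\notin\mathfrak m^2$, some $v_j$ or some $v_j^*$ is a unit.

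We check that some $v_j$ is a unit. The self-duality of $\Theta$ gives a $Z_\phi$-linear isomorphism $\Hom(\cW,\Theta\star\cW)\simeq\Hom(\Theta\star\cW,\cW)$ carrying $v$ to $v^*$. If all $v_j$ lay in $\mathfrak m$, then $v$, and hence $v^*$, would lie in $\mathfrak m$ times these modules. This would give $f\in\mathfrak m^2$.

So $v$ is a split injection on that stalk, and the cone of $\cW\to\Theta\star\cW$ lies in $\cP$. Its images under all vector bundles also lie in $\cP$. Therefore $v:\cA(\cE)\to\cA(\cE\otimes\Theta)$ has torsion-free cokernel, and
\begin{equation}\label{eq:regular}
v:\cA(\cE)/f\longrightarrow\cA(\cE\otimes\Theta)/f\quad\text{is injective for every }\cE .
\end{equation}
Suppose that $\cA(\cE)\neq\Gamma(\cE)$. Then some $h\in\Gamma(\cE)$ is divisible by $f$ in $\cA(\cE)$ but not in $\Gamma(\cE)$. The divisor $f=0$ of $X_\phi$ is reduced. Over the generic point of $\Spec Z_\phi/f$ it is a quotient of the nilpotent cone of $\mathfrak{sl}_2$, so there $h$ can vanish only where $v$ does. By the Nullstellensatz and exactness of $\Gamma$, there are $g\in Z_\phi\smallsetminus(f)$ and $w:\cE\to\Theta^{\otimes c}$ with $w(h)\equiv g\,v^{\otimes c}\pmod f$. Thus $g\,v^{\otimes c}$ vanishes in $\cA(\Theta^{\otimes c})/f$. By \eqref{eq:regular}, $g$ vanishes in $\cA(\OO)/f=Z_\phi/f$, a contradiction.

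\smallskip
\emph{Step 3: tensor powers of $V$.} Let $\phi$ be arbitrary. Both $R\Gamma(X_\phi,V^{\otimes c})$ and $\cA(V^{\otimes c})$ lie in degree $0$. By Lemma \ref{lem:geometry}(2), each equals its module of sections over $U'$: the first because $X_\phi$ is Cohen--Macaulay, and the second because it is maximal Cohen--Macaulay. They agree over $U'$ by Steps 1 and 2. So $K(V^{\otimes c})=0$.

\smallskip
\emph{Step 4: all representations.} For any $Y$, the object $T_Y\cW$ is a summand of $T_YB$, which is filtered by objects $\cF_\x$. By Lemma \ref{lem:bound}, $\cA(Y)$ lies in degrees $\geq0$. So $K(Y)$ lies in degrees $\geq-1$, uniformly in $Y$.

Every $Y$ embeds, with torsion-free cokernel, in a sum of tensor powers of $V$. Indeed, let $\mathrm{St}$ be the Steinberg module for a large power of $\ell$. Then $Y$ embeds in $\mathrm{St}\otimes\mathrm{St}\otimes Y$, which is tilting by the tensor identity and Kempf vanishing. Tilting modules of $\GL_n$ and $\mathrm{Sp}_{2n}$ are summands of sums of tensor products of exterior powers of $V$. Finally, $\bigwedge^cV$ embeds in $V^{\otimes c}$ by antisymmetrization.

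If $K\neq0$, let $j$ be minimal such that $H^jK(Y)\neq0$ for some $Y$. Then $H^jK$ is left exact, so $H^jK(Y)$ embeds in a sum of modules $H^jK(V^{\otimes c})$. These vanish by Step 3, a contradiction.
\end{proof}

\subsection{Essential surjectivity}

\begin{proposition}\label{prop:es}
The functor $\Act:\Perf(X_\phi)\to\D_\phi$ is an equivalence.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:ff}, its image is a thick subcategory. It is stable under the spectral action. We first show that it contains $B$. For a set $J$ of constituents of type D, put $\cL_J=\bigotimes_{\tau\in J}\det V_\tau$. This bundle is trivial on $X_{\phi_M}$, so $\cL_J\star B\simeq B$, and $\cL_J\star\cW$ is an indecomposable summand of $B$. The fibres of the $\cL_J$ at $\phi$ are distinct characters of $S_\phi$. By full faithfulness we obtain $|\Omega|$ non-isomorphic summands. By Proposition \ref{prop:blocks} these are all of them.

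We now show that the image contains $i_{b!}\D_\phi^b$, by induction on $|b|$. Let $\x$ be dominant with $b_\x=b$, and let $\chi$ be its character. There is a tensor product $\cE$ of exterior powers of the $V_\tau$ and $V_\tau^\vee$ that has $\chi$ as an extremal weight. To see this, treat each constituent separately, and adjust $\epsilon$ with the bundles $\det V_{\psi_j}$. The object $\cE\star B$ lies in the image. It is filtered by objects $\cF_\y$ with $|\y|\leq|\x|$, one of which is $\cF_\x$.

By Lemma \ref{lem:bound}, $\cE\star B$ is supported on strata of norm at most $|b|$. Its stalk at $b$ is an iterated extension of projectives, so it has $I_\x$ as a summand. The part of $\cE\star B$ supported on strata of smaller norm lies in the image, by induction. There are no specializations between distinct strata of the same norm. Hence $i_{b!}i_b^*(\cE\star B)$ lies in the image, and so does $\cF_\x$. We conclude by Proposition \ref{prop:blocks}.
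\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The functor $\Act$ is $Z$-linear and preserves compact objects. So its right adjoint is continuous and commutes with base change over $Z$. By Proposition \ref{prop:es}, the unit and counit become isomorphisms after base change to $Z_\phi$, for every generic $\phi$. A closed point of $U$ has residue field $k$ or a field of characteristic $0$, and $Z_\phi$ is faithfully flat over its local ring. So these base changes are jointly conservative over $U$. This proves (1).

Let $\phi$ be of Langlands--Shahidi type. Then no two of the $\tau_i$ are conjugate, and all have type A or D. Lemma \ref{lem:moves} applies to all data, without restriction on the degrees. By \eqref{eq:dominant}, it gives $i_{b\sharp}I_\x\simeq i_{b!}I_\x$ for every dominant $\x$, with $b=b_\x$. These objects generate $i_{b!}\D_\phi^b$. Since $i_{b\sharp}$ is left adjoint to $i_b^*$, they have no maps to $i_{b'!}\D_\phi^{b'}$ for $b'\neq b$. This proves (2).
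\end{proof}

\section{Some applications to the cohomology of local Shimura varieties}\label{sec:app}

Let $G$ be classical. The first corollary is a mod $\ell$ form of the Kottwitz conjecture.

\begin{corollary}
Let $\phi$ be irreducible over $k$. The irreducible $k$-representations of the pure inner forms of $G$ with parameter $\phi$ are in bijection $\epsilon\mapsto\pi_\epsilon$ with the characters of $S_\phi$. For every $k$-representation $Y$ of ${}^LG$ there is a $W_E$-equivariant isomorphism
\[
T_Y\pi_\epsilon\simeq\bigoplus_{\epsilon'}\pi_{\epsilon\epsilon'}\boxtimes\Hom_{S_\phi}(\epsilon',Y\circ\phi).
\]
\end{corollary}

\begin{proof}
The equivalence of Theorem \ref{thm:cusp} matches projective objects. So it comes from an equivalence between the module categories of $R'\rtimes A$ and $\mathcal H$. The simple $R'\rtimes A$-modules are the characters of $A$, placed at the closed point of $X_\phi$. On them, $T_Y$ is the tensor product with the fibre $Y\circ\phi$.
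\end{proof}

Let $\mu$ be the highest weight of $\std$, and let $b\in B(G,\mu)$ be basic. For an open pro-$p$ subgroup $K\subset G(E)$, let $\mathcal M_K$ be the associated local Shimura variety over a complete algebraically closed field.

\begin{corollary}
For every generic $\phi$ over $k$, the complex $R\Gamma_c(\mathcal M_K,O)\otimes_ZZ_\phi$ is concentrated in degree $\dim\mathcal M_K$. Its cohomology is a projective object of $\D_\phi^b$, and in particular has no $\ell$-torsion.
\end{corollary}

\begin{proof}
By \cite[\S IX.3]{FS}, this complex, shifted by $\dim\mathcal M_K$, is the stalk at $b$ of $T_\std$ or $T_{\std^\vee}$ applied to the image in $\D_\phi$ of $i_{1!}\,\text{c-Ind}_K^{G(E)}O$. That image lies in $\cP$, so Proposition \ref{prop:hecke} applies.
\end{proof}

\end{document}
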